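# Roots of unity control the degrees of invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a representation of a complex reductive group $G$. If an element of $G$ multiplies a tuple of vectors by a root of unity of order $q$, then every homogeneous invariant not vanishing at that tuple has degree divisible by $q$. We prove that, up to a polynomial, this is the only reason why generators of high degree are ever needed. For connected $G$, this gives a degree bound exponential in the rank of $G$, whereas Derksen's bound is exponential in its dimension. The degree needed to generate the invariants of a cubic form in $n$ variables, or of an $n\times n\times n$ tensor, is $2^{\Theta(n)}$. For finite $G$, the degree is polynomial in $\dim V$ and the largest order of an element. The proof combines a systolic-type inequality on the Kempf–Ness quotient with effective base point freeness.

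## 1. Introduction

Let $G$ be a reductive group over $\mathbb C$, not necessarily connected, and let $\ell$ be the dimension of a maximal torus $T$. Let $V$ be a rational representation. Put $R=\mathbb C[V]^G$ and $r=\dim R\le\dim V$.

A vector is *null* if all homogeneous invariants of positive degree vanish at it. Let $\beta_G(V)$ be the least $D$ such that the invariants of degree at most $D$ generate $R$. Let $\sigma_G(V)$ be the least $D$ such that the homogeneous invariants of degrees $1,\dots,D$ cut out the null cone. Then $\sigma_G(V)\le\beta_G(V)$. The problem of bounding these numbers goes back to Hilbert; see [DK].

### Previous results

**Upper bounds.** Popov [Po] gave the first explicit bound for semisimple groups, and Wehlau [We] gave bounds for tori. The best general bound known to me is Derksen's [De]. Suppose that $G\subset\mathbb C^t$ is defined by equations of degree at most $H$, and that the representation has finite kernel and matrix entries of degree at most $A$. Then
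$$\sigma_G(V)\le H^{t-\dim G}A^{\dim G},\qquad \beta_G(V)\le\max\{2,\tfrac38 r\,\sigma_G(V)^2\}.$$
This gives $d^{O(n^2)}$ for forms of degree $d$ in $n$ variables, and $2^{O(n^2)}$ for $n\times n\times n$ tensors. Polynomial bounds are known for special actions, such as matrix semi-invariants [DM1].

For finite groups, Noether's bound $\beta\le|G|$ has been improved in terms of $|G|$ [CD, HMP]. Göbel [Gö] proved a bound quadratic in $\dim V$ for permutation representations.

**Lower bounds.** Derksen and Makam [DM2] proved $\sigma\ge 2^{\Omega(n)}$ for 4-tuples of cubic forms and for 9-tuples of tensors. They later reduced the numbers of copies to 3 and 5 [DM3]. Their method transfers lower bounds from a torus to $G$.

This leaves a gap between $2^{\Omega(n)}$ and $2^{O(n^2)}$. It also raises a general question: can a connected group need much larger degrees than its maximal torus? We show that it cannot.

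### New results

**Definition.** Let $\tau=\tau_G(V)$ be the largest order of a root of unity $\zeta$ such that
$$gu=\zeta u\quad\text{for some } g\in G \text{ and some non-null } u\in V^{\oplus(\ell+1)}.$$
Put $\tau=0$ if there is no non-null $u$.

A homogeneous invariant of degree $d$ that does not vanish at such a $u$ forces $\zeta^d=1$. Hence $\tau\le\sigma_G(V^{\oplus j})$ for all $j\ge \ell+1$.

For non-null $v\in V$, let $q(v)$ be the greatest common divisor of the degrees of the homogeneous invariants not vanishing at $v$. This is the degree period studied in [BI].

**Theorem A.** *For every reductive group $G$ and every representation $V$,*
$$\sigma_G(V)\le 6400\,(r+2)^4\,\tau^4,\qquad \beta_G(V)\le 6400\,(r+2)^5\,\tau^4 .$$
*More precisely, let $v$ be non-null. Then $q(v)\le\tau$, and every multiple of $q(v)$ larger than $6400(r+1)^2(r+2)^2\tau^4$ is the degree of a homogeneous invariant not vanishing at $v$.*

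*For all $j\ge\ell+1$, the number $\tau$ determines both degree bounds up to a polynomial:*
$$\tau\le\sigma_G(V^{\oplus j})\le\beta_G(V^{\oplus j})\le 6400\,\big((\dim V)^2+2\big)^5\tau^4. \tag{1}$$

**Corollary 1 (connected groups).** *If $G$ is connected, then $\tau_G(V)=\sigma_T(V)$. Hence*
$$\beta_G(V)\le 6400\,(r+2)^5\,\sigma_T(V)^4.$$
*If the weights of $V$, written as vectors in $\mathbb Z^\ell$, have Euclidean length at most $A$, where $A\ge1$, then*
$$\beta_G(V)\le 6400\,(r+2)^5(\ell+1)^4A^{4\ell}.$$

**Corollary 2 (forms and tensors).** *Let $n\ge2$ and $d\ge3$.*

*(a) For $\mathrm{SL}_n$ acting on $S^d\mathbb C^n$,*
$$\frac{n(d-1)^{n-1}}{\gcd(n,d)}\le\sigma\le\beta\le 6400\,(r+2)^5\,n^4d^{4(n-1)}.$$
*Thus $\sigma$ and $\beta$ are $d^{\Theta(n)}$, with absolute implied constants.*

*(b) For $(\mathrm{SL}_n)^d$ acting on $(\mathbb C^n)^{\otimes d}$,*
$$n(d-1)^{n-1}\le\sigma\le\beta\le 6400\,(n^d+2)^5\,n^4d^{2dn}.$$
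*Thus $\sigma$ and $\beta$ are $2^{\Theta(n)}$ for each fixed $d$.*

*The same growth rates hold for tuples of any length.*

**Corollary 3 (finite groups).** *Let $G\subset \mathrm{GL}_n(\mathbb C)$ be finite. Then $\tau$ is the largest order of an eigenvalue of an element of $G$, and*
$$\tau\le\sigma\le\beta\le 6400\,(n+2)^5\tau^4.$$
*In particular, $\beta\le n^{9+o(1)}$ for all finite subgroups of $\mathrm{GL}_n(\mathbb Q)$.*

### The method

The main step concerns the projective quotient $X=\operatorname{Proj}R$. Choose $M$ divisible by $1,\dots,\tau$ such that $R_M$ generates $\bigoplus_jR_{jM}$. Then $R_M$ embeds $X$ in a projective space, with hyperplane bundle $L$. For an irreducible closed subvariety $Z\subset X$ of dimension $m$, put
$$\deg Z=(L^m\cdot Z)/M^m .$$
This number does not depend on $M$.

**Theorem B.** *Every irreducible closed subvariety $Z\subset X$ of dimension $m\ge1$ satisfies*
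$$\deg Z\ge(160\,m\,\tau^2)^{-2m}.$$

Integrality of intersection numbers gives a bound involving the *least common multiple* of the orders of the roots of unity. In our applications this can be doubly exponential in $n$. Theorem B replaces the least common multiple by the *maximum*.

To prove it, we give $X$ its Kempf–Ness metric. We show that an approximate eigenvalue at a minimal vector is close to a root of unity of order at most $\tau$ (§3). It follows that no subvariety can be thinner than about $\tau^{-2}$ (§4). A width–volume inequality then bounds its volume, and hence its degree, from below (§5). This passage from topology to volume is modelled on Gromov's systolic inequality [Gr]. Finally, the Angehrn–Siu method turns Theorem B into invariants of low degree (§6).

## 2. Results used

Fix a maximal compact subgroup $K\subset G$ and a $K$-invariant Hermitian inner product on $V$, linear in the first variable. Write $\mathfrak k\subset\mathfrak g$ for the Lie algebras and $\pi:V\to\operatorname{Spec}R$ for the quotient map. Call $v$ *balanced* if $v\perp\mathfrak g v$. We use the same notation for $V^{\oplus j}$, with the direct sum inner product.

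**Theorem 2.1** (Kempf–Ness [KN]; see also [Sc]). *Each fibre of $\pi$ contains exactly one $K$-orbit of balanced vectors. It lies in the unique closed $G$-orbit of the fibre.*

In particular, nonzero balanced vectors are non-null.

For a compact metric space $Z$, the *Hausdorff content* $\mathrm{HC}_n(Z)$ is the infimum of $\sum r_i^n$ over all covers of $Z$ by balls of radii $r_i$.

**Theorem 2.2** (Nabutovsky [Na, Theorem 1.4(2)]). *If $Z$ is a compact metric space and $4n\,\mathrm{HC}_n(Z)^{1/n}<\delta$, then there is a continuous map from $Z$ to an $(n-1)$-dimensional polyhedron each of whose fibres lies in an open ball of radius $\delta$.*

This sharpens results of Guth, of Liokumovich–Lishak–Nabutovsky–Rotman, and of Papasoglu. It is essential for us that the constant is polynomial in $n$.

**Theorem 2.3** (Braun–Greb–Langlois–Moraga [BGLM, Corollary 3], applied to $\mathbb P(V)$). *The variety $X$ is of Fano type. That is, there is an effective $\mathbb Q$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample.*

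**Theorem 2.4** (Angehrn–Siu [AS], in the form of Kollár [Ko, Theorem 6.4]). *Let $(X,\Delta)$ be a projective klt pair, $N$ an ample $\mathbb Q$-Cartier $\mathbb Q$-divisor, and $x\in X$. Suppose that positive numbers $c(m)$ satisfy $\sum_{m=1}^{\dim X}m/c(m)\le1$, and that $N^m\cdot Z>c(m)^m$ for every irreducible subvariety $Z\ni x$ of dimension $m\ge1$. Then there is an effective $\mathbb Q$-Cartier $\mathbb Q$-divisor $D\equiv N$ such that $x$ is an isolated point of the non-klt locus of $(X,\Delta+D)$.*

**Theorem 2.5** (Boutot [Bo]; Lipman–Teissier [LT, Theorem 2.1]). *The ring $R$ has rational singularities. In an $r$-dimensional local ring with rational singularities, the integral closure of $I^r$ is contained in $I$, for every ideal $I$ and $r\ge1$.*

We also use Kawamata–Viehweg vanishing and the Monge–Ampère measure of a continuous plurisubharmonic function [BT]. Finally, we use Weyl's polarization theorem [Wy], which gives $\beta_G(V^{\oplus j})\le\beta_G(V^{\oplus\dim V})$ for all $j$.

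## 3. Approximate eigenvalues

Write $\mathbf e(s)=e^{2\pi\mathrm i s}$, and let
$$F=\{a/q:\ a\in\mathbb Z,\ 1\le q\le\tau\}\subset\mathbb R .$$

**Lemma 3.1.** *Let $j\ge1$, and let $v\in V^{\oplus j}$ be a balanced unit vector. Then $\tau\ge1$, and for all $k\in K$ and $s\in\mathbb R$,*
$$\operatorname{dist}(s,F)\le\tfrac14\|kv-\mathbf e(s)v\|.$$

*Proof.* Let $\mathfrak s$ be a maximal abelian subalgebra of the fixed algebra of $\operatorname{Ad}k$ in $\mathfrak k$. Then $\dim\mathfrak s\le\ell$. Choose an orthonormal basis $(e_i)$ of $V$ consisting of common eigenvectors of $k$ and $\mathfrak s$:
$$ke_i=\mathbf e(s+\theta_i)e_i,\quad |\theta_i|\le\tfrac12,\qquad \xi e_i=2\pi\mathrm i\,\chi_i(\xi)e_i\quad(\xi\in\mathfrak s).$$
Write $v=(v_1,\dots,v_j)$, and put $b_i=\sum_h|\langle v_h,e_i\rangle|^2$. Since $v$ is a balanced unit vector, $b$ lies in the polytope
$$P=\Big\{c:\ c_i\ge0,\ \sum c_i=1,\ \sum c_i\chi_i=0\Big\}.$$
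Choose a vertex $c$ of $P$ with $\sum c_i\theta_i^2\le\sum b_i\theta_i^2$, and put $\bar\theta=\sum c_i\theta_i$. Since $|\mathbf e(\theta)-1|\ge4|\theta|$ for $|\theta|\le\frac12$,
$$\bar\theta^{\,2}\le\sum c_i\theta_i^2\le\sum b_i\theta_i^2\le\tfrac1{16}\|kv-\mathbf e(s)v\|^2 .$$
It remains to show that $s+\bar\theta\in F$.

Let $I$ be the support of $c$. As $c$ is a vertex, the $\chi_i$ with $i\in I$ are affinely independent. So $|I|\le\ell+1$, and $c$ spans the space of linear relations among them. Because $\sum c_i(\bar\theta-\theta_i)=0$, there is $\xi\in\mathfrak s$ with $\chi_i(\xi)=\bar\theta-\theta_i$ for all $i\in I$.

As in the closed orbit criterion of [DM2], we place the weight vectors in separate copies of $V$. Put
$$u=(\sqrt{c_i}\,e_i)_{i\in I}\in V^{\oplus|I|}.$$
Then $k\exp(\xi)u=\mathbf e(s+\bar\theta)u$.

We claim that $u$ is balanced. The real linear functional
$$A\mapsto-\mathrm i\langle Au,u\rangle=-\mathrm i\sum c_i\langle Ae_i,e_i\rangle$$
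on $\mathfrak k$ is invariant under $\operatorname{Ad}k$ and $\operatorname{Ad}\exp\mathfrak s$. An invariant inner product identifies it with an element of $\mathfrak k$ that is fixed by $\operatorname{Ad}k$ and commutes with $\mathfrak s$. By maximality, this element lies in $\mathfrak s$. But the functional vanishes on $\mathfrak s$, since $\sum c_i\chi_i=0$. Hence it is zero.

So $u$ is balanced and nonzero, hence non-null. By the definition of $\tau$, we get $\tau\ge1$ and $s+\bar\theta\in F$. ∎

We will use the following consequence of Theorem 2.1:

$(*)$ If $\pi(\zeta u)=\pi(u)$, and $v$ is balanced with $\pi(v)=\pi(u)$, then $\zeta v\in Kv$.

Indeed, $\zeta v$ is balanced, and $\pi(\zeta v)=\pi(\zeta u)=\pi(v)$.

**Lemma 3.2.**

1. *For every non-null $v\in V$, we have $q(v)\le\tau$.*
2. *For every $j\ge1$, we have $\tau_G(V^{\oplus j})=\tau_G(V)$.*
3. *If $\tau\ge1$, then adding trivial summands to $V$ does not change $\tau$.*

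*Proof.* For (1), apply $(*)$ with $u=v$ and $\zeta=\mathbf e(1/q(v))$.

For (2), the inequality $\ge$ is clear. Conversely, suppose that $gu=\zeta u$, where $u$ is a non-null tuple of any length. By $(*)$, there are a balanced unit tuple $v$ and $k\in K$ with $kv=\zeta v$. Lemma 3.1 shows that $\zeta$ has order at most $\tau_G(V)$.

For (3), a nonzero component in a trivial summand forces $\zeta=1$. ∎

## 4. Subvarieties of the quotient are wide

From now on assume $R\ne\mathbb C$, so that $\tau\ge1$. Let
$$\Sigma=\{v\in V:\ v\text{ balanced},\ \|v\|=1\}/K,\qquad \operatorname{dist}(Kv,Kw)=\min_{k\in K}\|kv-w\|.$$
The circle of unit scalars acts isometrically on this compact metric space.

By Theorem 2.1, the natural map $\Sigma/S^1\to X$ is a continuous bijection, hence a homeomorphism for the classical topology. We give $X$ the quotient metric, and we give subvarieties the restricted metric. Put
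$$\delta=\frac1{20\tau^2}.$$

For $b\in\Sigma$, define $\rho_b(s)=\operatorname{dist}(\mathbf e(s)b,b)$. This function is even, subadditive and 1-periodic. By Lemma 3.1,
$$4\operatorname{dist}(s,F)\le\rho_b(s)\le2\pi|s|. \tag{2}$$

Distinct points of $F$ are at least $\tau^{-2}$ apart. If $\operatorname{dist}(s,F)<\frac12\tau^{-2}$, let $\lambda(s)$ be the nearest point of $F$, and put $\varepsilon(s)=s-\lambda(s)$. The function $\varepsilon$ is odd and 1-periodic, and
$$\varepsilon(s)\equiv s\pmod{\tfrac1M\mathbb Z}. \tag{3}$$
By (2), $\varepsilon(s)$ is defined whenever $\rho_b(s)\le8\delta$ for some $b$.

**Lemma 4.1.** *If $\rho_b(s)\le4\delta$ and $\rho_b(t)\le4\delta$, then $\varepsilon(s+t)=\varepsilon(s)+\varepsilon(t)$.*

*Proof.* Write $\rho=\rho_b$ and $(s_1,s_2,s_3)=(s,t,-s-t)$. Then $\sum\rho(s_j)\le16\delta$. Put $\lambda_j=\lambda(s_j)$ and
$$y=\sum\lambda_j=-\sum\varepsilon(s_j).$$
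We must show that $y=0$. By (2), we have $|y|\le4\delta<1/(3\tau)$, and
$$\rho(\lambda_j)\le\rho(s_j)+2\pi|\varepsilon(s_j)|\le3\rho(s_j).$$
Each $\lambda_j$ has denominator at most $\tau$. So any integer multiple of $\lambda_j$ is congruent modulo 1 to $n'\lambda_j$ for some integer $n'$ with $|n'|\le\tau/2$. Therefore, for every integer $n$,
$$\rho(ny)\le\frac\tau2\sum\rho(\lambda_j)\le24\tau\delta=\frac6{5\tau}.$$

Suppose that $y\ne0$. Then some multiple $ny$ lies in $[\frac1{3\tau},\frac2{3\tau}]$. Since $F$ does not meet $(0,1/\tau)$, inequality (2) gives $\rho(ny)\ge\frac4{3\tau}$. This is a contradiction. ∎

**Proposition 4.2.** *Let $Z\subset X$ be an irreducible closed subvariety of dimension $m\ge1$. Let $\{U_i\}$ be a finite open cover of $Z$, with each $U_i$ contained in an open ball of radius $\delta$. Then some $2m+1$ members of the cover have a common point.*

*Proof.* We will trivialize $L^{-1}$ on each $U_i$ so that the transition functions have continuous logarithms.

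*Step 1: local trivializations.* Let $a_i\in\Sigma$ lie over the centre of the ball containing $U_i$. Let $\tilde U_i\subset\Sigma$ be the preimage of $U_i$. For $b\in\tilde U_i$, the set
$$S_i(b)=\{s\in\mathbb R/\mathbb Z:\ \operatorname{dist}(\mathbf e(s)a_i,b)<\delta\}$$
is open and nonempty. For $s,s_0\in S_i(b)$, the triangle inequality gives $\rho_b(s-s_0)<2\delta$.

Let $\nu_{i,b}$ be the probability measure on $S_i(b)$ with density proportional to $\max\{0,\delta-\operatorname{dist}(\mathbf e(s)a_i,b)\}$. Choose $s_0\in S_i(b)$, and define
$$\phi_i(b)=s_0+\int\varepsilon(s-s_0)\,d\nu_{i,b}(s)\ \in\ \mathbb R/\tfrac1M\mathbb Z .$$
By Lemma 4.1 and (3), this does not depend on $s_0$. It is continuous in $b$, because the same $s_0$ works near $b$ and the density varies continuously in the supremum norm. By construction,
$$\phi_i(\mathbf e(t)b)=\phi_i(b)+t.$$

Let $\Phi:V\to\mathbb C^{\dim R_M}$ be given by a basis of $R_M$. It induces a nowhere zero map on $\Sigma$, with $\Phi(\mathbf e(t)b)=\mathbf e(Mt)\Phi(b)$. Hence
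$$b\mapsto\mathbf e(-M\phi_i(b))\,\Phi(b)$$
is circle invariant. It defines a continuous, nowhere zero section of the tautological bundle $L^{-1}$ over $U_i$. The transition functions between these sections are $\mathbf e(M(\phi_i-\phi_j))$.

*Step 2: logarithms.* Suppose that $U_i\cap U_j\ne\emptyset$. Fix $t_{ij}\in\mathbb R$ with $\operatorname{dist}(\mathbf e(t_{ij})a_i,a_j)<2\delta$. For $b\in\tilde U_i\cap\tilde U_j$, $s\in S_i(b)$ and $s'\in S_j(b)$, the triangle inequality gives
$$\rho_b(s-s'-t_{ij})<4\delta .$$
So we may define the real number
$$\psi_{ij}(b)=t_{ij}+\iint\varepsilon(s-s'-t_{ij})\,d\nu_{i,b}(s)\,d\nu_{j,b}(s').$$
The function $\psi_{ij}$ is continuous and circle invariant, so it descends to $U_i\cap U_j$.

Fix $s_0\in S_i(b)$ and $s_0'\in S_j(b)$. Two applications of Lemma 4.1 give
$$\varepsilon(s-s'-t_{ij})=\varepsilon(s_0-s_0'-t_{ij})+\varepsilon(s-s_0)-\varepsilon(s'-s_0').$$
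Integrating and using (3), we obtain $\psi_{ij}\equiv\phi_i-\phi_j\pmod{\frac1M\mathbb Z}$. Thus the transition functions are $\mathbf e(M\psi_{ij})$.

*Step 3: the Chern class.* By the exponential sequence, $c_1(L|_Z)$ is represented, up to sign, by the Čech cocycle
$$M(\psi_{ij}+\psi_{jk}-\psi_{ik}),\qquad i<j<k.$$
This is a cocycle on the given cover, with values in the sheaf of locally constant integer functions. Its $m$-th cup power is a Čech $2m$-cocycle on the same cover, and it represents $\pm c_1(L|_Z)^m$.

If no $2m+1$ members of the cover meet, this cocycle is zero. That contradicts $L^m\cdot Z>0$. ∎

**Corollary 4.3.** *We have $\mathrm{HC}_{2m}(Z)\ge(\delta/8m)^{2m}=(160\,m\,\tau^2)^{-2m}$.*

*Proof.* Otherwise Theorem 2.2 gives a map $f$ from $Z$ to a $(2m-1)$-dimensional polyhedron, with every fibre inside an open $\delta$-ball. By compactness, each point of $f(Z)$ has a neighbourhood whose preimage lies in such a ball. Since $f(Z)$ has covering dimension at most $2m-1$, these neighbourhoods have a finite open refinement in which no $2m+1$ members meet. Its pullback to $Z$ contradicts Proposition 4.2. ∎

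## 5. Volume and degree

Let $\mathcal S^n$ denote spherical Hausdorff measure, normalized as the limit of $\inf\sum r_i^n$ over covers by balls whose maximal radius tends to zero. Then $\mathrm{HC}_n\le\mathcal S^n$. On a Kähler manifold of complex dimension $m$ with Kähler form $\omega$, we have $\mathcal S^{2m}=\pi^{-m}\int\omega^m$. (In this formula and in (4), $\pi$ is the number.)

Theorem B follows from Corollary 4.3 and the next proposition. Its proof is a form of Kähler reduction. We give the details because $Z$ may lie in the singular or strictly semistable locus.

**Proposition 5.1.** *Every irreducible closed subvariety $Z\subset X$ of dimension $m$ satisfies $\mathcal S^{2m}(Z)\le\deg Z$.*

*Proof.* We use induction on $m$; the case $m=0$ is trivial. By induction, proper closed subvarieties of $Z$ have $\mathcal S^{2m}$-measure zero. So it suffices to bound the measure of a dense Zariski open subset $Z^\circ$.

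*Step 1: a smooth family of closed orbits.* Let $p$ be the quotient map from the set of non-null vectors to $X$. Let $V_j$ be the set of non-null vectors whose $G$-orbit has dimension at most $j$. It is closed in the non-null locus and stable under $G\times\mathbb C^*$, so $p(V_j)$ is closed.

Take the least $j$ with $Z\subset p(V_j)$, and put
$$Z^\circ=Z\setminus p(V_{j-1}),\qquad W=V_j\cap p^{-1}(Z^\circ),$$
with the reduced structure. Every $G$-orbit in $W$ has dimension $j$. It is closed, since its boundary would contain an orbit of smaller dimension over the same point of $Z^\circ$. Hence each fibre of $W\to Z^\circ$ is a single $(G\times\mathbb C^*)$-orbit, and it contains a balanced unit vector.

Shrink $Z^\circ$ so that it is smooth. The set of points at which $W$ is smooth and $W\to Z^\circ$ is a submersion is open, and it is nonempty by generic smoothness. It is also stable under $G\times\mathbb C^*$, so it is a union of fibres. After shrinking $Z^\circ$ again, $W\to Z^\circ$ is a submersion of complex manifolds.

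*Step 2: a local family of balanced vectors.* Fix $z_0\in Z^\circ$, a balanced unit vector $w_0$ over it, and holomorphic coordinates $z\in\mathbb C^m$ centred at $z_0$. The tangent space to the fibre at $w_0$ is $\mathbb Cw_0+\mathfrak gw_0$. Choose a local holomorphic section of $W\to Z^\circ$ of the form
$$u(z)=w_0+Jz+O(|z|^2),$$
where $J$ is linear and injective, with image orthogonal to that tangent space. Dividing by $\langle u(z),w_0\rangle$, we may assume $\langle u(z),w_0\rangle=1$. Then
$$\|u(z)\|^2=1+\|Jz\|^2+O(|z|^3).$$

Choose $B_1,\dots,B_j\in\mathrm i\mathfrak k$ such that the vectors $B_aw_0$ form a complex basis of $\mathfrak gw_0$. All orbits in $W$ have dimension $j$, so the $B_aw$ form a basis of $\mathfrak gw$ for $w\in W$ near $w_0$. Such a $w$ is therefore balanced exactly when the $j$ real equations $\langle B_aw,w\rangle=0$ hold.

Substitute $w=e^Au(z)$, where $A=\sum t_aB_a$ and $t\in\mathbb R^j$. At $(t,z)=(0,0)$, the derivative of the equations in $t$ is the positive definite matrix $2\operatorname{Re}\langle B_aw_0,B_bw_0\rangle$. Their derivative in $z$ is zero, by the choice of $J$. The implicit function theorem gives a smooth $A(z)=O(|z|^2)$ such that
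$$w(z)=e^{A(z)}u(z)$$
is balanced.

Since $\langle A(z)w_0,w_0\rangle=0$, we have $\langle A(z)u(z),u(z)\rangle=O(|z|^3)$. It follows that
$$\log\|w(z)\|^2=\|Jz\|^2+O(|z|^3)$$
and
$$\operatorname{dist}(z,z_0)\le\Big\|\frac{w(z)}{\|w(z)\|}-w_0\Big\|=\|Jz\|+O(|z|^2).$$

*Step 3: the Kähler form.* Define a continuous function $\varphi$ on $X$ by
$$\varphi(p(w))=\log\|w\|^2-\tfrac1M\log\|\Phi(w)\|^2\qquad(w\ne0\text{ balanced}).$$
Let $\omega_{FS}=\frac{\mathrm i}2\partial\bar\partial\log\|\cdot\|^2$ be the Fubini–Study form of the ambient projective space. The map $\Phi(w(z))=\Phi(u(z))$ is holomorphic in $z$. So $\varphi$ is smooth on $Z^\circ$, and
$$\omega:=\tfrac1M\omega_{FS}+\tfrac{\mathrm i}2\partial\bar\partial\varphi=\tfrac{\mathrm i}2\partial\bar\partial\log\|w(z)\|^2 .$$

By Step 2, $\omega$ is a Kähler form on $Z^\circ$ whose norm at $z_0$ is $z\mapsto\|Jz\|$. The distance estimate in Step 2 holds at every point of $Z^\circ$. So along any $C^1$ path, the upper right derivative of the distance from the starting point is at most the $\omega$-speed. Hence $\operatorname{dist}$ is at most the Riemannian distance of $\omega$, and
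$$\mathcal S^{2m}(Z^\circ)\le\pi^{-m}\int_{Z^\circ}\omega^m. \tag{4}$$

*Step 4: the total mass.* Take a projective resolution $\tilde Z\to Z$ that is an isomorphism over $Z^\circ$. Let $\vartheta$ be the pullback of $\omega_{FS}/M$. The pullback of $\varphi$ is continuous, and it is $\vartheta$-plurisubharmonic outside a proper analytic subset. It is therefore $\vartheta$-plurisubharmonic everywhere.

The Bedford–Taylor measure $(\vartheta+\frac{\mathrm i}2\partial\bar\partial\varphi)^m$ is positive and equals $\omega^m$ on $Z^\circ$. By Stokes' theorem, its total mass is $\int_{\tilde Z}\vartheta^m=\pi^m\deg Z$. Together with (4), this proves the proposition and Theorem B. ∎

## 6. Proof of Theorem A

The first two bounds are trivial if $R=\mathbb C$. So let $v\in V$ be non-null.

**The divisor.** Put $V'=V\oplus\mathbb C^2$, with trivial action on $\mathbb C^2$. Its invariant ring is $R'=R[x_0,x_1]$, and $\tau$ is unchanged by Lemma 3.2. The normal variety $X'=\operatorname{Proj}R'$ has dimension $r+1$. Let $x\in X'$ be the image of $(v,0,0)$.

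Let $H$ be the prime divisor $\{x_0=0\}$. The function $x_0/x_1$ is a uniformizer along $H$. So a multiple $M'H$ is a hyperplane section for the embedding by $R'_{M'}$. In particular, $H$ is ample and $\mathbb Q$-Cartier, and $H^m\cdot Z=\deg Z$.

A nonzero regular function on $X'\setminus H$ has the form $f/x_0^h$, with $f\in R'_h$ not divisible by $x_0$. Its pole along $H$ has order $h$. Therefore
$$H^0(X',\mathcal O(dH))=\{f/x_0^d:\ f\in R'_d\}.$$

Let $d$ be a positive multiple of $q(v)$. The degrees of the homogeneous invariants not vanishing at $v$ form a semigroup that generates the group $q(v)\mathbb Z$. So there are homogeneous $a,b\in R$, both nonzero at $v$, with $\deg a-\deg b=d$.

The function $x_0^db/a$ is a local equation for $dH$ at $x$. Thus $dH$ is Cartier near $x$. The section $f/x_0^d$ generates $\mathcal O(dH)$ at $x$ exactly when $f(v,0,0)\ne0$.

**An isolated non-klt point.** Put $\kappa_m=(160m\tau^2)^2$ and
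$$d_0=\sum_{m=1}^{r+1}m\kappa_m=6400\,(r+1)^2(r+2)^2\tau^4 .$$
Assume $d>d_0$, and set $c(m)=d_0/\kappa_m$. Then $\sum m/c(m)=1$. By Theorem B for $V'$, every $m$-dimensional irreducible subvariety $Z\subset X'$ satisfies
$$(dH)^m\cdot Z\ge(d/\kappa_m)^m>c(m)^m .$$
Choose $\Delta$ on $X'$ as in Theorem 2.3. Theorem 2.4 gives an effective $D\equiv dH$ such that $x$ is an isolated point of the non-klt locus of $(X',\Delta+D)$.

**Lifting a section.** Since $dH$ need not be Cartier everywhere, we spell out the usual argument. Let $\mu:Y\to X'$ be a log resolution of $(X',\Delta+D+H)$, and put
$$B=K_Y+\big\lceil\mu^*(dH-K_{X'}-\Delta-D)\big\rceil,\qquad\mathcal F=\mu_*\mathcal O_Y(B).$$
The divisor $dH-K_{X'}-\Delta-D\equiv-(K_{X'}+\Delta)$ is ample. Kawamata–Viehweg vanishing gives $H^1(Y,\mathcal O_Y(B))=0$. The Leray spectral sequence then gives $H^1(X',\mathcal F)=0$.

We have $\mu_*B=dH-\lfloor\Delta+D\rfloor\le dH$, so $\mathcal F\subset\mathcal O(dH)$. Near $x$, where $dH$ is Cartier, $\mathcal F$ is $\mathcal O(dH)$ times the multiplier ideal of $(X',\Delta+D)$. Hence $x$ is an isolated point of the support of $\mathcal O(dH)/\mathcal F$. Both maps in
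$$H^0(\mathcal O(dH))\to H^0(\mathcal O(dH)/\mathcal F)\to\mathcal O(dH)\otimes\mathbb C(x)$$
are therefore surjective.

We obtain $f\in R'_d$ with $f(v,0,0)\ne0$. Its restriction to $V$ is the required invariant of degree $d$.

By Lemma 3.2, $q(v)\le\tau$. So we can take $d\le d_0+\tau$, which proves
$$\sigma_G(V)\le6400\,(r+2)^4\tau^4.$$

**Generators.** Write $\sigma=\sigma_G(V)$. We show that $\beta_G(V)\le r\sigma$, by a direct application of Theorem 2.5.

Let $A$ be the subalgebra, and $I$ the ideal, of $R$ generated by $R_1,\dots,R_\sigma$. These invariants cut out the null cone. So $I$ is primary to the homogeneous maximal ideal, and $R$ is finite over $A$.

Let $f\in R_d$ with $d>r\sigma$. It satisfies an equation
$$f^n+a_1f^{n-1}+\dots+a_n=0,\qquad a_j\in A_{jd}.$$
A monomial of degree $jd$ in the generators of $A$ has at least $jr$ factors, so $a_j\in I^{jr}$. Thus $f$ is integral over $I^r$. By Theorem 2.5, $f$ lies in the localization of $I$ at the homogeneous maximal ideal, and hence in $I$. As $d>\sigma$, it follows that $f$ is a sum of products of invariants of smaller degree. This proves the bound on $\beta_G(V)$.

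Finally, the lower bound in (1) was noted after the definition of $\tau$. The upper bound holds for every $j\ge1$. It follows from Weyl's theorem, Lemma 3.2(2), and the bound just proved, applied to $V^{\oplus\dim V}$. ∎

## 7. Proofs of the corollaries

Recall that the invariants of a torus are spanned by the monomials of weight zero. So a vector is non-null for $T$ exactly when $0$ lies in the convex hull of the weights occurring in it.

### Proof of Corollary 1

Choose $K$ so that $T\cap K$ is a maximal torus of $K$.

*The inequality $\tau\le\sigma_T(V)$.* Suppose that $gu=\zeta u$, with $u$ a non-null tuple. By $(*)$, we have $kv=\zeta v$ for a nonzero balanced tuple $v$ and some $k\in K$. Since $K$ is connected, we may conjugate so that $k\in T$. Then every weight occurring in $v$ takes the value $\zeta$ at $k$.

The tuple $v$ is non-null for $T$, and so is any vector of $V$ with the same set of weights. Hence some sum of $h$ of these weights, with repetitions allowed and $1\le h\le\sigma_T(V)$, is zero. This gives $\zeta^h=1$.

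*The inequality $\sigma_T(V)\le\tau$.* Let $v\in V$ be non-null for $T$. By Carathéodory's theorem, there are affinely independent weights $\chi_i$ occurring in $v$, and positive integers $a_i$ with greatest common divisor 1, such that
$$\sum a_i\chi_i=0.$$
This relation gives an invariant monomial of degree $a=\sum a_i$ that does not vanish at $v$. We show that $a\le\tau$.

Take unit weight vectors $e_i$ of weights $\chi_i$, and put $u=(\sqrt{a_i}\,e_i)_i$. This tuple has at most $\ell+1$ entries. It is balanced for $G$, because $\sum a_i\chi_i=0$ and each root vector sends $e_i$ to a vector orthogonal to $e_i$.

Choose integers $b_i$ with $\sum a_ib_i=1$. Then $\sum a_i(1/a-b_i)=0$. As in Lemma 3.1, there is $\xi\in\operatorname{Lie}(T\cap K)$ with $\chi_i(\xi)=1/a-b_i$ for all $i$. So $\exp(\xi)u=\mathbf e(1/a)u$, and $a\le\tau$.

*The explicit bound.* By Cramer's rule and Hadamard's inequality, each $a_i$ is at most $A^\ell$. So $\sigma_T(V)\le(\ell+1)A^\ell$. ∎

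### Proof of Corollary 2

**Upper bounds.** Encode a monomial of $S^d\mathbb C^n$ by its exponent vector $\alpha\in\mathbb Z^n$, which has length at most $d$. Encode a basis tensor by its indicator vector $\alpha\in\{0,1\}^{dn}$, which has length $\sqrt d$.

In both cases, $T$-invariant monomials correspond to relations
$$\sum a_i\alpha_i=c\,(1,\dots,1),\qquad a_i\in\mathbb Z_{\ge0}.$$
The degree of such a monomial is $nc/d$ for forms and $nc$ for tensors.

If a vector is non-null for $T$, then $(1,\dots,1)$ is a nonnegative combination of linearly independent vectors $\alpha_i$ from its support. By Cramer's rule, the coefficients become integers after multiplication by the absolute value $c$ of a nonzero maximal minor. Hadamard's inequality gives $c\le d^n$ for forms and $c\le d^{dn/2}$ for tensors. Hence
$$\sigma_T(S^d\mathbb C^n)\le nd^{n-1},\qquad\sigma_T\big((\mathbb C^n)^{\otimes d}\big)\le nd^{dn/2}.$$
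Now apply Corollary 1. For the growth rate in (a), note that $r\le\dim S^d\mathbb C^n\le(d+1)^{n-1}$.

**Lower bound for forms.** We use the familiar chain polynomial
$$f=x_1^{d-1}x_2+x_2^{d-1}x_3+\dots+x_{n-1}^{d-1}x_n+x_n^d .$$
It is nonsingular. Indeed, at a critical point the equations $x_i\partial_if=0$ show successively that all its monomials vanish. So $x_n=0$ and $x_ix_{i+1}=0$ for all $i$. Since $d\ge3$, the equation $\partial_if=0$ then gives $x_{i-1}=0$ for $i\ge2$. Thus the discriminant does not vanish at $f$, and $f$ is non-null.

Let $Q=(d-1)^{n-1}$, and let $\zeta$ be a primitive $Q$-th root of unity. The diagonal matrix $g$ defined by
$$gx_i=\zeta^{(1-d)^{i-1}}x_i$$
fixes $f$. Its determinant is $\zeta^E$ with $E\equiv1\pmod{d-1}$, so $\det g$ has order $Q$.

Let $P$ be a nonzero $\mathrm{SL}_n$-invariant of degree $h>0$. Then $n\mid dh$, and $P(gf)=(\det g)^{dh/n}P(f)$. So $P(f)\ne0$ forces $nQ\mid dh$. Since $\gcd(Q,d)=1$, we get $h\ge nQ/\gcd(n,d)$.

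**Lower bound for tensors.** View $f$ as a symmetric tensor. Its $\mathrm{SL}_n$-orbit closure contains a nonzero balanced symmetric tensor $w$. By symmetry, each of the $d$ factors contributes equally to $\langle Aw,w\rangle$ for $A\in\mathfrak{sl}_n$. So $w$ is balanced for $(\mathrm{SL}_n)^d$, and $f$ is non-null for that group.

A nonzero homogeneous invariant of $(\mathrm{SL}_n)^d$ has degree $h$ divisible by $n$. If it does not vanish at $f$, then restricting it to symmetric tensors gives $nQ\mid dh$. Hence $nQ\mid h$.

For tuples, the lower bounds follow by restriction to one summand. The upper bounds follow from the last inequality of (1), which holds for all $j$. ∎

### Proof of Corollary 3

For a finite group, we have $\ell=0$ and $r=n$, and every nonzero vector is non-null. So the first statement is Theorem A.

If $G\subset\mathrm{GL}_n(\mathbb Q)$, an eigenvalue of order $q$ has degree at most $n$ over $\mathbb Q$. The standard lower bound for Euler's function gives $q=O(n\log\log n)$. Hence $\beta\le n^{9+o(1)}$. ∎

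## 8. Remarks

**Tensor networks.** For $m\ge2$, let $(\mathrm{GL}_D)^m$ act by conjugation on tuples in $\operatorname{End}(\mathbb C^D)^{\otimes m}$. Acuaviva et al. [A+] showed that invariants of degree $e^{\tilde O(mD^2)}$ suffice to decide gauge equivalence, and that degree $e^{\Omega(mD)}$ is necessary. Here the rank is $mD$, and the weights have length at most $\sqrt{2m}$. Corollary 1 and (1) give generators of degree $e^{O(mD\log m)}$. This matches their lower bound for each fixed $m$, up to the constant in the exponent.

**Dependence on the dimension.** The bound on $\beta$ must involve $r$. For $n\ge2$, the group of diagonal $n\times n$ sign matrices of determinant 1 has $\tau=2$ and $\beta=n$.

**What remains open.** I do not claim that the exponents in Theorem A are optimal, and Corollary 2 does not determine the base of the exponential. The proof uses characteristic zero throughout. It would also be interesting to know whether a polynomial bound still holds when $\tau$ is defined using single vectors instead of $(\ell+1)$-tuples.
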